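\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\title{\textsc{Lattice-free simplices that defeat branch-and-cut: The optimal lower bound for cutting planes and general disjunctions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\eps}{\varepsilon}
\newcommand{\setcond}[2]{\left\{#1 \, : \, #2 \right\}}
\newcommand{\thmtitle}[1]{\textup{(#1.)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Cook, Coullard and Tur\'an showed in 1987 that the absence of integral points in a rational polytope in $\R^n$ can always be proved with $n^{O(n)}$ cutting planes. We show that this order is optimal. There are simplices, given by $n+1$ inequalities of polynomial size, for which every such proof has $n^{\Omega(n)}$ steps. The bound persists if branching on general disjunctions is allowed, with no restriction on the coefficients. It also persists if cuts and branchings may come from arbitrary lattice-free sets of dimension up to $(1-\eps)n$. Thus the worst-case size of cutting-plane proofs, of branch-and-bound trees and of branch-and-cut trees is $n^{\Theta(n)}$, and none of these methods can match the best known algorithms for integer programming. The result follows from a general lower bound in terms of the volumes of sections of a convex body.
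\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} Primary: 90C10, Secondary: 52C07, 11H06, 03F20.

\medskip
\noindent\emph{Keywords:} branch-and-cut; cutting plane; lattice-free set; simplex; stabbing planes; subspace flatness; entropy

\section{Introduction}

\subsection*{Background information}

Averkov, Kr\"umpelmann and Nill \cite{AKN15} found the largest integral simplices with one interior integral point and bounded the lattice diameter of maximal lattice-free polytopes. One of their motivations comes from integer optimization. There, every lattice-free set gives rise to cutting planes \cite{Bal71}, and sets much more complicated than slabs are needed for finite convergence in the mixed-integer case \cite{DPW12}. We take up the question behind this motivation: how fast can a method based on such sets be?

The basic task is to prove that a polytope $K\subseteq\R^n$ has no integral point. One may \emph{cut}, that is, add an inequality justified by a lattice-free set. One may also \emph{branch}, that is, treat the different sides of a lattice-free set separately. Cook, Coullard and Tur\'an \cite{CCT87} proved that $n^{O(n)}$ Chv\'atal--Gomory cuts always suffice.

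The known lower bounds are considerably smaller. Bounds of order about $2^n$, for systems with exponentially many inequalities, are due to Chv\'atal, Cook and Hartmann \cite{CCH89} for cutting planes, and to Dadush and Tiwari \cite{DT20} and Dey, Dubey and Molinaro \cite{DDM23} for branching on general split disjunctions. For systems of polynomial size, superpolynomial bounds were proved by Pudl\'ak \cite{Pud97} for Chv\'atal--Gomory cuts and by Dash \cite{Das10} for split cuts. For general branching, also known as the stabbing planes proof system \cite{BFI18}, Gl\"aser and Pfetsch \cite{GP24} obtained the bound $2^{n^{1/6-o(1)}}$. The last three results rest on interpolation and monotone circuit complexity. All these lower bounds concern $0/1$ programs, which always have refutations of size $2^{O(n)}$.

Meanwhile, Reis and Rothvoss \cite{RR23} showed that integer programs can be solved in time $(\log n)^{O(n)}$, up to a polynomial in the input size. So it was conceivable that the bound of Cook, Coullard and Tur\'an is far from the truth.

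\subsection*{Overview of new results and related open questions}

We prove that their bound has the correct order, and that neither branching nor stronger cuts change it. We exhibit simplices with descriptions of polynomial size for which every branch-and-cut refutation has $n^{\Omega(n)}$ steps. A single step may use any lattice-free set of dimension at most $(1-\eps)n$. Some such restriction is necessary, because a lattice-free simplex of dimension $n$ refutes itself in one step.

To our knowledge, this is the first superexponential lower bound for any of these systems, and the first bound of the form $2^{\Omega(n)}$ for general branching on a system of polynomial size. It also shows that the algorithm of \cite{RR23} is asymptotically faster in the worst case than every branch-and-cut algorithm of this kind, however its cuts and branchings are chosen.

Three questions remain open. First, we have not optimized the constant in the exponent, and ours is small. Second, our simplices come from random lattices, and we do not know explicit ones. Third, the argument needs variables with a large range, so it does not give a bound $2^{\Omega(n)}$ for $0/1$ programs of polynomial size.

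\subsection*{Organization of the paper and proof ideas}

Section~\ref{sec:results} states the results and Section~\ref{sec:background} lists the tools that we quote.

Our simplices have the property that all their sections of intermediate dimension are smaller than the simplex itself by a factor $n^{\Omega(n)}$, when volumes are normalized by the lattice. This reflects the large Rankin constants of random lattices \cite{Thu98}, whose relevance for lattice algorithms was pointed out in \cite{GHKN06}. For lower bounds on Kannan's enumeration algorithm, see \cite{HS08}. Our task is to turn this property into a bound for arbitrary trees.

As in the Prover--Delayer games of proof complexity \cite{PI00,BGL13}, an adversary walks down the tree. He keeps a convex set, and he moves to a child whose share of the volume is not much smaller than its share of the leaves. Volume alone is not enough for this, since each disjunction deletes a lattice-free set at no cost, and a long sequence of cuts could erode everything.

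Two devices overcome this. When the set becomes thin with respect to the lattice, the adversary passes to a section, with a loss that depends on the codimension only (Section~\ref{sec:cells}). And when a thin part is cut off, he does not discard it. Instead he discards a few caps of very small volume, chosen so that the thin parts can never combine to something substantial (Section~\ref{sec:caps}). The caps are located with the entropy function of the set, which is known as the entropic barrier in optimization \cite{BE19}. Sections~\ref{sec:general} and~\ref{sec:simplices} complete the proofs.

\section{Main results}\label{sec:results}

\subsection*{Basic notation and terminology}

Logarithms are natural. A \emph{half-space} may be open or closed. A \emph{flat} is a translate $A$ of a linear subspace $W\subseteq\R^n$ spanned by integral vectors. It is \emph{integral} if it meets $\Z^n$. Volumes in $A$ are normalized so that $\Z^n\cap W$ has determinant one.

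A \emph{projection of rank $d$} of $A$ is an affine map $\pi:A\to\R^d$ whose linear part maps $\Z^n\cap W$ onto $\Z^d$. If $A$ is integral, we also require $\pi(A\cap\Z^n)=\Z^d$. The fibers of $\pi$ are flats, and the volume of a set is the integral of the volumes of its fibers. Let $A'\subseteq A$ be integral flats. Then $\pi|_{A'}=\iota\circ\pi_0$, where $\pi_0$ is a projection of $A'$ of some rank $d_0\le d$ and $\iota$ is an injective affine map with $\iota(\Z^{d_0})\subseteq\Z^d$. We call $\pi_0$ the \emph{induced} projection.

A \emph{disjunction of rank at most $r$} is a finite family of half-spaces whose union contains $\pi^{-1}(\Z^s)$ for some projection $\pi$ of $\R^n$ of rank $s\le r$. A half-space and its complement form a disjunction of rank $0$. A \emph{split} $\{\langle w,x\rangle\le b\}$, $\{\langle w,x\rangle\ge b+1\}$ with $w\in\Z^n$ and $b\in\Z$ has rank $1$. The facets of a lattice-free polyhedron in $\R^s$, that is, one without interior integral points, give a disjunction of rank $s$.

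Let $K\subseteq\R^n$ be convex. Consider a finite rooted tree whose edges are labeled with half-spaces. For a node $v$, let $K_v$ be the intersection of $K$ with the labels on the path from the root to $v$. The tree is a \emph{branching refutation of $K$ of rank $r$} if $K_v=\emptyset$ for every leaf $v$, and the labels of the edges leaving each inner node form a disjunction of rank at most $r$.

In a \emph{branch-and-cut refutation of rank $r$}, an inner node $v$ may instead have a single child, whose edge is labeled with a \emph{cut}. This is a half-space containing $K_v\cap(D_1\cup\dots\cup D_m)$ for some disjunction $D_1,\dots,D_m$ of rank at most $r$. The \emph{length} of the refutation is its number of inner nodes. A \emph{cutting-plane proof} is such a refutation with cuts only. Chv\'atal--Gomory, Gomory mixed-integer and split cuts all have rank $1$.

\subsection*{Bounds for simplices}

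\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is an $n$-dimensional simplex $S_n\subseteq\R^n$ without integral points, defined by $n+1$ inequalities whose coefficients are integers with $O(n^3)$ bits, such that the following holds. For each fixed $\eps\in(0,2/3]$ and all sufficiently large $n$, every branching refutation of $S_n$ of rank $(1-\eps)n$ has at least
\[
 n^{\eps n/7000}
\]
leaves.
\end{theorem}

\begin{corollary}\label{cor:cuts}
For each fixed $\eps\in(0,2/3]$ and all sufficiently large $n$, every branch-and-cut refutation of $S_n$ of rank $(1-\eps)n$ has length at least $n^{\eps n/8000}$. Consequently, for $1\le r\le(1-\eps)n$, the worst-case length of a shortest refutation of rank $r$, over all rational polytopes in $\R^n$ without integral points, is $n^{\Theta(n)}$. This holds for cutting-plane proofs, for branching refutations and for branch-and-cut refutations.
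\end{corollary}

\subsection*{A bound for general convex bodies}

Theorem~\ref{thm:main} is derived from the following criterion.

\begin{theorem}\label{thm:general}
Let $n$ exceed a suitable absolute constant, let $0<\alpha\le1/3$ and $\sigma>0$, and let $K\subseteq\R^n$ be a compact convex set such that
\begin{enumerate}[(i)]
\item $\vol(\pi(K))\ge(\log n)^{8d}$ for every projection $\pi$ of $\R^n$ of rank $d\le(1-\alpha)n$;
\item $\vol(K\cap A)\le\sigma$ for every flat $A$ whose codimension lies in $[\alpha n,(1-\alpha)n]$.
\end{enumerate}
Then every branching refutation of $K$ of rank $(1-2\alpha)n$ has at least
\[
 (\log n)^{-n}\left(\frac{\vol(K)}{\sigma}\right)^{1/635}
\]
leaves.
\end{theorem}

\section{Background results}\label{sec:background}

The only deep ingredient is the subspace flatness theorem. The exponent of the logarithm has since been lowered \cite{LRR26}, but its value does not matter here.

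\begin{theorem}\label{thm:RR}\thmtitle{Reis and Rothvoss \cite{RR23}}
There is an absolute constant $C$ with the following property. Let $Q\subseteq\R^d$ be a convex body and $s>0$. Suppose that $\vol(\pi(Q))\ge s^j$ for every projection $\pi$ of $\R^d$ of rank $j$, where $1\le j\le d$. Then every translate of $Cs^{-1}\log^3(2d)\,Q$ contains an integral point.
\end{theorem}

We write $h(q):=-\int q\log q$ for the entropy of a probability density $q$, and $q^*$ for the supremum of a function $q$. We use Pr\'ekopa's theorem, by which marginals of log-concave functions are log-concave. We also use Gr\"unbaum's inequality: a half-space containing the barycenter of a log-concave probability density has measure at least $1/e$. See \cite{BGVV14,LV07} for these and the other standard facts from convex geometry used below.

\begin{proposition}\label{prop:lc}
Let $q$ be a log-concave probability density on $\R^d$, where $d\ge1$. Then
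\begin{enumerate}[(a)]
\item $\int\sqrt q\le2^d/\sqrt{q^*}$;
\item the set $\{q\ge e^{-3d}q^*\}$ has measure at least $1/2$;
\item $e^{h(q)}\le4^d/q^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), integrate $q((y+y_0)/2)\ge\sqrt{q(y)q(y_0)}$ over $y$ and let $q(y_0)$ tend to $q^*$. By (a), the complement of the set in (b) has measure at most $(2e^{-3/2})^d<1/2$. Jensen's inequality gives $h(q)\le2\log\int\sqrt q$, which yields (c).
\end{proof}

Let $\kappa_i$ be the volume of the $i$-dimensional Euclidean unit ball.

\begin{theorem}\label{thm:thunder}\thmtitle{Thunder \cite{Thu98}; see also \cite{SW14}}
Let $\Lambda\subseteq\R^n$ be a Haar-random lattice of determinant one and let $1\le k\le n-1$. The expected number of primitive sublattices of rank $k$ and determinant at most $H$ is $c_{n,k}H^n$, where
\[
 c_{n,k}=c_{n,n-k}=\frac1n\binom nk\prod_{i=1}^k\frac{\kappa_{n-i+1}\,\zeta(i)}{\kappa_i\,\zeta(n-i+1)}
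\]
and $\zeta(1)$ is read as $1$.
\end{theorem}

\begin{theorem}\label{thm:helly}\thmtitle{Mixed-integer Helly theorem; \cite{Hof79,AW12}}
If finitely many convex subsets of $\R^n$ have no common point in $\Z^s\times\R^{n-s}$, then the same is true for some subfamily with at most $2^s(n-s+1)$ members.
\end{theorem}

\section{Cells}\label{sec:cells}

In Sections~\ref{sec:cells}--\ref{sec:general}, we fix $K$, $\alpha$ and $\sigma$ as in Theorem~\ref{thm:general} and put
\[
 \rho:=(\log n)^4,\qquad R:=\rho^2,\qquad\theta:=R^{10n}\sigma.
\]
As $n$ is large, $\rho$ exceeds every absolute constant that occurs.

\subsection*{Wide sets}

A bounded convex set $Q\subseteq\R^d$, where $1\le d\le n$, is \emph{wide} if $\vol(\pi(Q))\ge\rho^j$ for every projection $\pi$ of $\R^d$ of rank $j$, for $1\le j\le d$.

\begin{lemma}\label{lem:wide}
Let $Q\subseteq\R^d$ be bounded and convex, with nonempty interior.
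\begin{enumerate}[(a)]
\item If $Q$ is wide, every translate of $\frac18Q$ has an integral point in its interior.
\item Suppose that $\vol(Q)<\rho^d$, but $\vol(\pi(Q))\ge\rho^j$ for all projections of rank $j<d$. Then $Q$ is contained in a polytope $P$ with at most $5^d$ facets such that each translate of $P$ contains at most $R^d$ integral points.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (a) follows from Theorem~\ref{thm:RR}.

For (b), choose $\lambda>1$ with $\vol(\lambda Q)=\rho^d$, and let $Z$ be the closure of $\lambda(Q-Q)$. The set $\lambda Q$ is wide, so $Z$ contains a fundamental domain of $\Z^d$. The Rogers--Shephard inequality gives $\vol(Z)\le(4\rho)^d$. Hence each translate of $2Z$ contains at most $\vol(3Z)\le R^d$ integral points. A $\frac12$-net of the boundary of the polar body of $Z$, of size at most $5^d$, defines a polytope between $Z$ and $2Z$. A translate of this polytope contains $Q$.
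\end{proof}

\subsection*{Passing to a fat section}

A \emph{piece} is a nonempty convex set $S\subseteq K$ that is relatively open in a flat of codimension $k\le(1-\alpha)n$. We call $k$ the codimension of $S$ and define the \emph{potential}
\[
 \Psi(S):=R^{10k}\vol(S).
\]
By hypothesis (ii),
\begin{equation}\label{eq:large}
 \Psi(S)>\theta\quad\Longrightarrow\quad k<\alpha n.
\end{equation}

A projection $\pi$ of $\aff(S)$ of rank $d$ is \emph{admissible} if $k+d\le(1-\alpha)n$. When $\pi$ is understood, $S_y$ denotes the fiber of the closure of $S$ over $y$, and $p_S(y):=\vol(S_y)$. The function $p_S$ is log-concave and attains its supremum $p_S^*$.

A piece $S$ is \emph{fat} if $p_S^*\le R^{-d}\vol(S)$ for every admissible projection, where $d$ is its rank. It is \emph{very fat} if the same holds with $R^{-9d}$ in place of $R^{-d}$. A \emph{cell} is a fat piece whose affine hull is an integral flat.

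Sections of a fat piece need not be fat, so we also need a weaker notion. For $\tau\ge0$, a piece $S$ is \emph{$\tau$-regular} if, for every admissible projection of rank $d\ge1$, the set
\begin{equation}\label{eq:level}
 \setcond{y\in\R^d}{p_S(y)\ge e^{-\tau}R^{-d}p_S^*}
\end{equation}
is wide.

\begin{lemma}\label{lem:bulk}
Let $S$ be a fat piece. For an admissible projection of rank $d\ge1$, let $M:=\{p_S\ge e^{-3d}p_S^*\}$. Then $\frac12M$ is wide. In particular, $S$ is $0$-regular.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lc}(b), at least half of the volume of $S$ lies over $M$. Since $S$ is fat, the image of $M$ under a projection of rank $j$ therefore has volume at least $R^j/2\ge(2\rho)^j$.
\end{proof}

The next lemma is applied many times along a path of the tree. It is therefore essential that its loss depends on $\tau$ and on the rank, but not on $n$.

\begin{lemma}\label{lem:section}\thmtitle{Fat integral sections}
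Let $S$ be a $\tau$-regular piece of codimension $k$ in an integral flat. Let $\pi_0$ be an admissible projection of rank $d_0\ge0$, and let $v$ be the largest volume of a fiber $S_y$ of $\pi_0$. Then there is a cell $S'\subseteq S$, contained in a fiber of $\pi_0$ over an integral point, with
\[
 \Psi(S')\ge e^{-\tau}R^{10k+9d_0}v.
\]
For $d_0=0$, this reads $\Psi(S')\ge e^{-\tau}\Psi(S)$.
\end{lemma}

\begin{proof}
We use induction on $\dim(S)$. Among the admissible projections whose fibers are contained in fibers of $\pi_0$, choose $\pi$, of rank $d\ge d_0$, so as to maximize $R^dp_S^*$. The maximum exists, because $S$ is bounded and $\Z^n$ has only finitely many sublattices of bounded determinant. If $d=0$, then $S$ is a cell and we are done.

Let $d\ge1$. Let $T_0=S_{y_0}$ be a fiber of maximal volume $V$. By the choice of $\pi$, we have $V\ge R^{d_0-d}v$, and the relative interior of $T_0$ is fat. However, $y_0$ need not be integral.

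Let $L$ be the set \eqref{eq:level}. By Lemma~\ref{lem:wide}(a), the interior of $y_0+\frac18(L-y_0)$ contains an integral point $y$. Put $T:=S_y$ and $T_1:=S_{2y-y_0}$. The point $2y-y_0$ lies in $y_0+\frac14(L-y_0)$, so log-concavity gives
\[
 \vol(T_1)\ge e^{-\tau'}V\quad\text{and}\quad\vol(T)\ge e^{-\tau'}V,\qquad\text{where }\tau':=\tfrac14(\tau+d\log R).
\]

We claim that the piece $S\cap\pi^{-1}(y)$, whose closure is $T$, is $\tau'$-regular. Fix an admissible projection of it of rank $j\ge1$, and extend it affinely to $\aff(S)$. Let $U$ and $U'$ be two of the sets $T_0,T_1,T$. The set $\frac12(U+U')$ lies in some $S_{y'}$, so its volume is at most $V$. On the other hand, we can apply the Brunn--Minkowski inequality to each fiber of $U$ and the largest fiber of $U'$. This gives
\[
 V\ge2^{-j}\sqrt{p_{U'}^*}\int\sqrt{p_U}\ge2^{-j}\vol(U)\sqrt{p_{U'}^*/p_U^*}.
\]
Taking $(U,U')=(T_0,T)$ and $(U,U')=(T_1,T_0)$, we obtain
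\[
 p_T^*\le4^jp_{T_0}^*\qquad\text{and}\qquad p_{T_0}^*\le4^je^{2\tau'}p_{T_1}^*.
\]
Let $u_1$ maximize $p_{T_1}$ and let $M:=\{p_{T_0}\ge e^{-3j}p_{T_0}^*\}$. Since $T\supseteq\frac12(T_0+T_1)$, every $u\in M$ satisfies
\[
 p_T\Bigl(\frac{u+u_1}2\Bigr)\ge\sqrt{p_{T_0}(u)\,p_{T_1}^*}\ge e^{-\tau'}(8e^{3/2})^{-j}p_T^*\ge e^{-\tau'}R^{-j}p_T^*.
\]
As $\frac12M$ is wide by Lemma~\ref{lem:bulk}, the claim follows.

Now apply the induction hypothesis to $S\cap\pi^{-1}(y)$ and the projection of rank $0$. It yields a cell of potential at least
\[
 e^{-2\tau'}R^{10(k+d)}V\ge e^{-\tau/2}R^{10k+8.5d+d_0}v\ge e^{-\tau}R^{10k+9d_0}v.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:cells}
\begin{enumerate}[(a)]
\item Every cell $S$ contains a very fat cell $B$ with $\Psi(B)\ge\Psi(S)$.
\item Let $S$ be a piece in an integral flat, and suppose that $\vol(\pi(S))\ge(2\rho)^d$ for every admissible projection $\pi$ of rank $d$. Then $S$ contains a cell of potential at least $e^{-n}\Psi(S)$.
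\item Let $S$ be a cell with barycenter $b$, and let $D$ be a half-space that meets $\frac12(b+S)$. Then $S\cap D$ contains a cell of potential at least $e^{-3n}\Psi(S)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If $S$ is not very fat, Lemmas~\ref{lem:bulk} and~\ref{lem:section} give a cell in $S$ of smaller dimension and larger potential. Repeat this step.

(b) Let $y_0$ maximize $p_S$. For $y\in\pi(S)$, the fiber over $\frac12(y+y_0)$ contains a translate of $\frac12S_{y_0}$. Hence $p_S\ge2^{-n}p_S^*$ on the wide set $\frac12(y_0+\pi(S))$. Thus $S$ is $n$-regular, and Lemma~\ref{lem:section} applies.

(c) Let $\frac12(b+z)\in D$ with $z\in S$. Write $D$ as $\{\ell\ge c\}$ or $\{\ell>c\}$ with $\ell$ linear, and put $S^+:=S\cap\{\ell\ge\ell(b)\}$. Then $\frac12(z+S^+)\subseteq S\cap D$. By Gr\"unbaum's inequality, $\vol(S^+)\ge\vol(S)/e$. As $S$ is fat, the image of $S^+$ under an admissible projection of rank $d\ge1$ has volume at least $R^d/e\ge(4\rho)^d$. Now apply (b) to the relative interior of $\frac12(z+S^+)$.
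\end{proof}

\subsection*{Reducible sets}

A bounded convex subset $T$ of an integral flat $A$ is \emph{reducible in $A$} if it is empty, or if there is a projection $\pi$ of $A$ of some rank $d$, with $1\le d\le(1-2\alpha)n$, such that
\begin{itemize}
\item each translate of $\pi(T)$ contains at most $R^d$ integral points, and
\item $T\cap\pi^{-1}(y)$ is reducible in $\pi^{-1}(y)$ for every $y\in\Z^d$.
\end{itemize}

\begin{lemma}\label{lem:reducible}
If $T$ is reducible in $A$, then every cell $S\subseteq T$ satisfies $\Psi(S)\le R^{\dim(A)}\theta$.
\end{lemma}

\begin{proof}
We use induction on $\dim(A)$. We may assume that $\Psi(S)>\theta$. Let $\pi$ and $d$ be as in the definition, and let $\pi_0$ be the induced projection of $\aff(S)$. By \eqref{eq:large}, $\pi_0$ is admissible.

The volume of $\pi_0(S)$ is the average number of integral points in its translates, so it is at most $R^d$. Hence some fiber of $\pi_0$ meets $S$ in volume at least $R^{-d}\vol(S)$. Lemma~\ref{lem:section}, with $\tau=0$, gives a cell $S'\subseteq T\cap\pi^{-1}(y)$ with $y\in\Z^d$ and $\Psi(S')\ge R^{-d}\Psi(S)$. By induction, $\Psi(S')\le R^{\dim(A)-d}\theta$.
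\end{proof}

\section{Removing small caps}\label{sec:caps}

Throughout this section, $B$ is a very fat cell and $H$ is a half-space. We divide the volume measures on all flats in $\aff(B)$ by $\vol(B)$. Thus $\vol(B)=1$, and densities and entropies on these flats refer to the rescaled measures. The measure on the target $\R^d$ of a projection is not changed, and neither is $\Psi$.

\subsection*{The entropy function}

For a flat $A\subseteq\aff(B)$ and $x\in B\cap A$, define
\[
 E_A(x):=\inf_\lambda\ \log\int_{B\cap A}e^{\lambda(u-x)}\,du,
\]
where $\lambda$ ranges over linear functionals. Since $x$ is a relative interior point of $B\cap A$, the infimum is attained. The minimizer yields a probability density $\mu_{A,x}=e^\ell$ on $B\cap A$, with $\ell$ affine, which has barycenter $x$ and entropy $E_A(x)$. Every density on $B\cap A$ with barycenter $x$ has entropy at most $E_A(x)$. Moreover, $E_A(x)\le\log\vol(B\cap A)$. By Pr\'ekopa's theorem, the function $x\mapsto E_{x+W}(x)$ is concave on $B$ for each fixed direction $W$.

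\begin{lemma}\label{lem:entropy}
Let $x\in B\cap H\cap A$ and $\mu:=\mu_{A,x}$.
\begin{enumerate}[(a)]
\item If $\vol(B\cap A)\le V$ and $E_A(x)\ge\log V-s$, then $\vol(B\cap H\cap A)\ge Ve^{-3s-3}$.
\end{enumerate}
Now assume $\vol(B\cap A)\le1$. Let $\pi$ be a projection of $A$ of rank $d\ge1$, let $A'$ be its fiber through $x$, let $\pi\mu$ be the marginal density of $\mu$, and put $p:=p_{B\cap A}$.
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item $E_{A'}(x)\ge E_A(x)-h(\pi\mu)$.
\item If $E_A(x)\ge-s$, then $\vol(B\cap H\cap A')\ge e^{-6s-8d}p^*$.
\item If $E_A(x)\ge-2t$ with $t\ge3$, then
\[
 Q:=\setcond{z\in B\cap H\cap A}{E_A(z)>-20(t+d)}
\]
satisfies $e^{h(\pi\mu)}\le12\cdot8^d\vol(\pi(Q))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $v:=\vol(B\cap H\cap A)$. Splitting $\mu$ into its parts inside and outside $H$ gives
\[
 h(\mu)\le\log2+\mu(H)\log v+(1-\mu(H))\log V.
\]
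Since $\mu(H)\ge1/e$, it follows that $\log(V/v)\le e(s+\log2)\le3s+3$.

(b) The difference $h(\mu)-h(\pi\mu)$ is the average entropy of the conditional densities on the fibers. The barycenters of these densities average to $x$. Jensen's inequality for the concave function $z\mapsto E_{z+W'}(z)$, where $W'$ is the direction of $A'$, gives the assertion.

(c) Let $Y$ have density $\pi\mu$. The entropy on each fiber is at most the logarithm of its volume, so $h(\mu)\le h(\pi\mu)+\E\log p(Y)$. By Jensen's inequality and Proposition~\ref{prop:lc}(a),
\[
 h(\pi\mu)+\tfrac12\E\log p(Y)\le\log\int\sqrt p\le d\log2-\tfrac12\log p^*.
\]
Eliminating $\E\log p(Y)$ gives $h(\pi\mu)\le d\log4-\log p^*-h(\mu)$. By (b),
\[
 E_{A'}(x)\ge\log p^*-2s-d\log4.
\]
Now apply (a) to $A'$ with $V=p^*$.

(d) Write $\mu=e^\ell$. We have $\int\ell\mu\le2t$ and $\int\max\{-\ell,0\}\,\mu\le1$, because $\vol(B\cap A)\le1$. Markov's inequality gives $\mu(\{\ell>18t\})\le1/6$. So the convex set $H\cap\{\ell\le18t\}$ has $\mu$-measure at least $1/6$. Let $\nu$ be $\mu$ conditioned on this set. Then $\nu$ is log-concave, $\nu\le6\mu$ and $\nu\le6e^{18t}$.

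Let $q:=\pi\nu$, and let $Y$ have density $q$. Fix $y$ with $q(y)\ge e^{-3d}q^*$, and let $q'$ be the density of $\frac12(y+Y)$. By log-concavity,
\[
 \int q'\log\frac{q'}q\le d\log2+\tfrac12\E\log q(Y)-\tfrac12\log q(y)\le d\log2+\tfrac32d\le3d.
\]
The density $\nu':=\nu\cdot\bigl((q'/q)\circ\pi\bigr)$ has marginal $q'$, and
\[
 h(\nu')\ge-\log(6e^{18t})-3d>-20(t+d).
\]
Hence its barycenter lies in $Q$. This barycenter projects to $\frac12(y+\E Y)$. Letting $y$ vary and using Proposition~\ref{prop:lc}(b), we get $\vol(\pi(Q))\ge2^{-d}/(2q^*)$. Finally, $q^*\le6(\pi\mu)^*\le6\cdot4^de^{-h(\pi\mu)}$ by Proposition~\ref{prop:lc}(c).
\end{proof}

\subsection*{A dichotomy for half-spaces}

The following proposition is the heart of the proof. The set $B\cap H$ may have considerable volume in both alternatives.

\begin{proposition}\label{prop:dichotomy}
Let $t\ge3$ satisfy $e^{-t}\Psi(B)\ge\theta$. Then at least one of the following holds.
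\begin{enumerate}[(A)]
\item $B\cap H$ contains a cell of potential at least $e^{-127t}\Psi(B)$.
\item There is a convex set $B'\subseteq B$, open in $\aff(B)$, with $\vol(B')\ge(1-2e^{-3t/4})\vol(B)$, such that $B'\cap H$ is reducible in $\aff(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_0:=\aff(B)$ and
\[
 F:=\setcond{x\in B}{E_{A_0}(x)>-t}.
\]
This set is convex and open in $A_0$, and it contains the barycenter of $B$. Every convex set $T\subseteq B$ disjoint from $F$ lies in a closed half-space $G$ disjoint from $F$. Such a half-space satisfies
\begin{equation}\label{eq:cap}
 \vol(B\cap G)\le e^{-t}.
\end{equation}
Indeed, the uniform density on $B\cap G$ has entropy $\log\vol(B\cap G)$, and its barycenter is not in $F$. We will \emph{mark} a small number of such sets $T$.

\emph{Construction of a tree of flats.} The root is $A_0$, and all nodes are integral flats in $A_0$. The \emph{level} of a node is its codimension in $A_0$. A node $A$ is \emph{active} if $F\cap H\cap A\ne\emptyset$. If $A$ is not active, we mark $B\cap H\cap A$ and make $A$ a leaf. We maintain that every active node $A$, of level $j$, has codimension at most $(1-\alpha)n$ in $\R^n$ and satisfies
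\begin{equation}\label{eq:invariant}
 j\log R\le t/8,\qquad E_A(x)>-t-j\log R\quad\text{for all }x\in F\cap H\cap A.
\end{equation}
This holds for the root.

Let $A$ be active. Since $B$ is fat, $\vol(B\cap A)\le1$. By \eqref{eq:invariant}, $E_A>-2t$ on $F\cap H\cap A$. For $d\ge1$, put
\[
 Q_d:=\setcond{z\in B\cap H\cap A}{E_A(z)>-20(t+d)}.
\]
These convex sets increase with $d$, contain $F\cap H\cap A$, and have nonempty interior in $A$.

\emph{Case 1: $\vol(\pi(Q_d))\ge\rho^d$ for every admissible projection $\pi$ of $A$ of rank $d\ge1$.}
Since the $Q_d$ increase, each of these sets $\pi(Q_d)$ is wide. Let $S$ be the relative interior of $B\cap H\cap A$. Lemma~\ref{lem:entropy}(c) gives
\[
 p_S\ge e^{-120t-128d}p_S^*\ge e^{-120t}R^{-d}p_S^*\qquad\text{on }\pi(Q_d).
\]
So $S$ is $120t$-regular. Lemma~\ref{lem:entropy}(a) gives $\vol(S)\ge e^{-6t-3}\ge e^{-7t}$, and hence $\Psi(S)\ge e^{-7t}\Psi(B)$. Now Lemma~\ref{lem:section} yields (A).

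\emph{Case 2: $\vol(\pi(Q_d))<\rho^d$ for some admissible projection $\pi$ of $A$ of rank $d\ge1$.}
Choose $\pi$ with $d$ minimal. Then Lemma~\ref{lem:wide}(b) applies to $\pi(Q_d)$ and gives a polytope $P\supseteq\pi(Q_d)$. For each facet inequality of $P$, we mark the set of points $z\in B\cap H\cap A$ for which $\pi(z)$ violates it. These sets are convex and disjoint from $F$. The children of $A$ are the fibers of $\pi$ over the integral points of $P$.

Let $x\in F\cap H\cap A$, and let $A'$ be the fiber of $\pi$ through $x$, integral or not. Lemma~\ref{lem:entropy}(d) gives $e^{h(\pi\mu_{A,x})}\le12(8\rho)^d\le R^d$. By Lemma~\ref{lem:entropy}(b), and because $B$ is very fat,
\[
 -t-(j+d)\log R<E_{A'}(x)\le\log\vol(B\cap A')\le-9(j+d)\log R.
\]
This shows that $(j+d)\log R\le t/8$ and that the active children satisfy \eqref{eq:invariant}. It also shows that $\Psi(B\cap A')>e^{-t}\Psi(B)\ge\theta$. So \eqref{eq:large} gives $d<\alpha n\le(1-2\alpha)n$.

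\emph{Counting the marked sets.} Assume that Case 1 never occurs. Regard the sets marked in Case 2 as additional leaves of level $j+d$ below $A$. Then $A$ has at most $R^d+5^d\le(2R)^d$ children, all of level $j+d$. It follows that there are at most $(2R)^i$ nodes of level $i$. All levels are at most $J:=t/(8\log R)$. So the number of marked sets is at most $2(2R)^J\le2e^{t/4}$.

For each nonempty marked set, remove from $B$ a closed half-space that contains it and satisfies \eqref{eq:cap}. The remainder $B'$ is convex and open in $A_0$, and $\vol(B')\ge1-2e^{-3t/4}$. At an inactive node $A$, the set $B'\cap H\cap A$ is empty. At an active node, its image under $\pi$ lies in $P$. By induction from the leaves, $B'\cap H\cap A$ is reducible in $A$ for every flat $A$ of the tree. For the root, this is (B).
\end{proof}

\section{Proof of the bound for convex bodies (Theorem~\ref{thm:general})}\label{sec:general}

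\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix a branching refutation of $K$ of rank $(1-2\alpha)n$. Let $N_v$ be the number of leaves in the subtree rooted at $v$, and put $\eta:=e^{3n}R^n\theta$.

Call a cell $S$ \emph{consistent with $v$} if, for every label $D$ on the path from the root to $v$, all cells contained in $S\setminus D$ have potential at most $\eta$. We do not require $S\subseteq K_v$. Consistency passes to cells contained in $S$. We prove by induction from the leaves that
\begin{equation}\label{eq:induction}
 \Psi(S)\le e^{3n}\eta N_v^{635}\qquad\text{for every cell $S$ consistent with $v$}.
\end{equation}

\emph{Leaves.} If $v$ is a leaf, then $K_v=\emptyset$. So the barycenter of $S$ lies outside some label $D$ on the path. By Corollary~\ref{cor:cells}(c), the set $S\setminus D$ contains a cell of potential at least $e^{-3n}\Psi(S)$. This gives \eqref{eq:induction}.

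\emph{Inner nodes.} Let $v$ have children $v_1,\dots,v_m$ with labels $D_1,\dots,D_m$. Put $w_i:=N_{v_i}/N_v$, and number the children so that $w_1$ is largest. Then $w_i\le1/2$ for $i\ge2$. Suppose that \eqref{eq:induction} fails at $v$. By Corollary~\ref{cor:cells}(a), it fails for a very fat cell $B$.

For each $i\ge2$, apply Proposition~\ref{prop:dichotomy} to $B$ with $H=D_i$ and $t=5\log(1/w_i)$. This is allowed, since $t\ge3$ and $e^{-t}\Psi(B)\ge N_v^{-5}\Psi(B)\ge\theta$.

Suppose that (A) holds for some $i$. Then we get a cell in $B\cap D_i$ of potential at least $w_i^{635}\Psi(B)$. It is consistent with $v_i$, which contradicts \eqref{eq:induction} at $v_i$.

So (B) holds for all $i\ge2$. Let $B'$ be the intersection of $B$ with the resulting sets. Since $2w_i^{15/4}\le w_i/2$, we have
\[
 \vol(B')\ge\tfrac12(1+w_1)\vol(B)\ge\max\{\tfrac12,w_1\}\vol(B).
\]
As $B$ is very fat, $B'$ is a cell. Moreover, $\Psi(B')\ge w_1\Psi(B)>e^{3n}\eta N_{v_1}^{635}$. By the induction hypothesis, $B'$ is not consistent with $v_1$. Hence there is a cell $T\subseteq B'\setminus D_1$ with $\Psi(T)>\eta$. Let $b$ be its barycenter.

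Let $\pi$ be a projection of $\R^n$ of rank $s\le(1-2\alpha)n$ with $\pi^{-1}(\Z^s)\subseteq D_1\cup\dots\cup D_m$. By \eqref{eq:large}, the induced projection $\pi_0$ of $\aff(T)$ is admissible. If $\pi_0$ has positive rank, the image of $\frac12(b+T)$ under $\pi_0$ is wide by Lemma~\ref{lem:bulk}, so it contains an integral point. If $\pi_0$ has rank $0$, then $\pi$ is constant and integral on $T$. In both cases, $\frac12(b+T)$ meets $\pi^{-1}(\Z^s)$.

Therefore $\frac12(b+T)$ meets some $D_i$, and $i\ge2$ because $T$ is disjoint from $D_1$. By Corollary~\ref{cor:cells}(c), the set $B'\cap D_i$ contains a cell of potential greater than $e^{-3n}\eta=R^n\theta$. But $B'\cap D_i$ is contained in a reducible set. This contradicts Lemma~\ref{lem:reducible} and proves \eqref{eq:induction}.

\emph{The root.} By hypothesis (i) and Corollary~\ref{cor:cells}(b), the interior of $K$ contains a cell of potential at least $e^{-n}\vol(K)$. This cell is consistent with the root. So the number $N$ of leaves satisfies
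\[
 e^{-n}\vol(K)\le e^{6n}R^{11n}\sigma N^{635}.
\]
Since $e^7R^{11}\le(\log n)^{635}$, the theorem follows.
\end{proof}

\section{Proofs of results on simplices (Theorem~\ref{thm:main} and Corollary~\ref{cor:cuts})}\label{sec:simplices}

\begin{lemma}\label{lem:lattice}
There is an absolute constant $c>0$ such that, for every large $n$, some lattice $\Lambda\subseteq\R^n$ of determinant one has the following property. For $1\le k\le n-1$, all sublattices of $\Lambda$ of rank $k$ have determinant at least $(cn)^{k(n-k)/(2n)}$.
\end{lemma}

\begin{proof}
Let $k\le n/2$. For $i\le k$, we have $\kappa_i\ge n^{-i/2}$ and $\kappa_{n-i+1}\le(C/n)^{(n-i+1)/2}$, with $C$ absolute. The product $\prod_{i\ge2}\zeta(i)$ converges, and $nk\le2k(n-k)$. Hence
\[
 c_{n,k}\le(C'/n)^{k(n-k)/2}
\]
for an absolute constant $C'$. By symmetry, this holds for all $k$. By Theorem~\ref{thm:thunder}, the expected number of primitive sublattices violating the asserted bound is at most $\sum_k(cC')^{k(n-k)/2}$. This is less than one if $c$ is small.
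\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda$ as in Lemma~\ref{lem:lattice} and put
\[
 \Delta:=\setcond{x\in\R^n}{x\ge0,\ x_1+\dots+x_n\le n/8}.
\]
Let $\Delta'$ be the dilate of $\Delta$ by the factor $2$ about its barycenter. Then $\vol(\Delta)\ge8^{-n}$ and $\vol(\Delta')\le(e/4)^n<1$. So some translate $\Delta'+u$ misses $\Lambda$.

\emph{A short description.} Choose an LLL-reduced basis of $\Lambda$ \cite{LLL82}. The product of the lengths of its vectors is at most $2^{n^2}$, and each length is at least $1$ by Lemma~\ref{lem:lattice}. So the basis matrix and its inverse have norm $2^{O(n^2)}$. We may take $u$ in the fundamental parallelepiped of this basis.

In the coordinates given by the basis, round the vertices of the $3/2$-dilate of $\Delta+u$ about its barycenter to $O(n^2)$ binary places. This gives a simplex $S_n$ with
\[
 \Delta+u\subseteq S_n\subseteq\Delta'+u.
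\]
In these coordinates, $\Lambda$ is $\Z^n$, the simplex $S_n$ has no integral point, and its facet inequalities have integer coefficients with $O(n^3)$ bits.

We now check the hypotheses of Theorem~\ref{thm:general} for $\alpha:=\eps/2$, using the original Euclidean structure.

\emph{Projections.} Let $\pi$ have rank $1\le d\le(1-\alpha)n$, and let $W$ be the kernel of its linear part. Then $\vol(\pi(S_n))$ equals $\det(\Lambda\cap W)$ times the Euclidean volume of the orthogonal projection of $S_n$ onto $W^\perp$. The simplex $\Delta$ contains the cube $[0,1/8]^n$, whose $d$-dimensional orthogonal projections have volume at least $8^{-d}$. Hence, for large $n$,
\[
 \vol(\pi(S_n))\ge8^{-d}(cn)^{\alpha d/2}\ge(\log n)^{8d}.
\]

\emph{Sections.} The simplex $\Delta'$ is covered by $4^n$ unit cubes. A $j$-dimensional section of a unit cube has Euclidean volume at most $\kappa_jn^{j/2}\le e^{\pi n}$. If $k\in[\alpha n,(1-\alpha)n]$, then $k(n-k)/(2n)\ge\alpha n/4$. So hypothesis (ii) holds with
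\[
 \sigma:=(4e^\pi)^n(cn)^{-\alpha n/4}.
\]

For large $n$, we thus have $\vol(S_n)/\sigma\ge n^{\alpha n/5}=n^{\eps n/10}$. Theorem~\ref{thm:general} gives at least $n^{\eps n/6350}(\log n)^{-n}\ge n^{\eps n/7000}$ leaves.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cuts}]
Consider a branch-and-cut refutation of $S_n$ of rank $(1-\eps)n$ and length $N$. By Theorem~\ref{thm:helly}, applied to the complements of the half-spaces, we may assume that every disjunction in it has at most $2^n$ members. Deleting members keeps all cuts valid and does not increase the length.

Replace each cut $H$ by a branching on $H$ and its complement. Below the complement, branch on the disjunction that justifies $H$. All children of this last branching have $K_v=\emptyset$ and become leaves. The result is a branching refutation of the same rank with at most $1+2^nN$ leaves. Theorem~\ref{thm:main} now gives $N\ge n^{\eps n/8000}$ for large $n$.

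For the matching upper bound, every rational polytope without integral points has a proof by $n^{O(n)}$ Chv\'atal--Gomory cuts \cite{CCT87}. Each such cut is a branching on a split with one empty side. So the upper bound holds for all three kinds of refutations.
\end{proof}

\end{document}
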